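\documentclass[12pt]{amsart}

\usepackage[hmargin=2.2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\OGr}{\widetilde{\operatorname{Gr}}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\HH}{{\rm H}}
\newcommand{\CC}{{\rm C}}
\newcommand{\Cell}{{\rm C}_{\rm cell}}
\newcommand{\OL}{{\rm O}\Lambda}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\lambda}
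\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\subseteq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Integral cohomology of oriented Grassmannians]{The integral cohomology rings of oriented Grassmannians via Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral cochain algebra of the Grassmannian $\OGr_k(n)$ of oriented $k$-planes in $\R^n$ up to quasi-isomorphism, for all $k$ and $n$. The answer is an explicit differential graded algebra of rank $2\binom nk$. It is obtained by adjoining one idempotent to the odd cohomology ring of Ellis, Khovanov and Lauda, and its differential is the commutator with the Schubert class of degree one. This expresses every cup product on $\OGr_k(n)$, with coefficients in any commutative ring, through signed Littlewood--Richardson numbers. It also follows that real Grassmannians and their Schubert varieties are formal over $\F_2$. The main step is to filter cochains by the number of zeros of the Wronskian in a real interval, which produces a strictly associative cup product on the cellular cochains.
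\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Schubert calculus describes the cohomology ring of a complex Grassmannian by a basis of Young diagrams and a rule for multiplying them. With mod~2 coefficients, the same rule works for the real Grassmannian $\Gr_k(n)$. For the double cover $\pi\colon\OGr_k(n)\to\Gr_k(n)$ this approach seems to break down at the start, since the Schubert cells are in general not cycles, even mod~2. In this paper we show that a Schubert calculus for $\OGr_k(n)$ exists on the level of cochains, over the integers, and we compute it.

\subsection{The problem and earlier results}

The problem is to describe the ring $\HH^*(\OGr_k(n);\Z)$. Once $2$ is inverted, the general theory of homogeneous spaces applies, see Borel \cite{Borel} and Franz \cite{Franz}. The difficulty lies at the prime~$2$.

Most of the literature concerns mod~2 coefficients and starts from the Gysin extension
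\begin{equation}\label{eq:gysin}
0\longrightarrow C\longrightarrow \HH^*(\OGr_k(n);\F_2)\overset{\delta}{\longrightarrow} K\longrightarrow 0 .
\end{equation}
Here the \emph{characteristic subring} $C$ and the \emph{anomalous module} $K$ are the cokernel and the kernel of multiplication by $w_1$ on $\HH^*(\Gr_k(n);\F_2)$. Classes outside $C$ are called anomalous. The mod~2 ring was found for $k=2$ by Korba\v s and Rusin \cite{KR}. For $k=3$, the computation begun by Basu and Chakraborty \cite{BC} and continued in \cite{CP,JP} was completed by Matszangosz and Wendt \cite{MW1}. They identified two obstacles for larger $k$, beyond the description of $K$ itself: the group $\Ext^1_C(K,C)$ containing the class of \eqref{eq:gysin} can be nonzero, and the $C$-module structure does not determine products of anomalous classes. For recent work on $k=4$, see \cite{Subotic}.

Less is known over $\Z$. The manifolds $\OGr_2(n)$ are complex quadrics, and Jovanovi\'c \cite{Jovanovic} computed some cases with $k=3$. We know of no description of the integral ring for $4\le k\le n-4$. Matszangosz and Wendt \cite{MW2} showed that all torsion is killed by $4$, and that elements of order $4$ occur for infinitely many $(k,n)$. In those cases the integral ring does not embed in the product of the rational and mod~2 rings.

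On the cochain level, the Schubert cell complex of $\Gr_k(n)$ goes back to Ehresmann \cite{Ehresmann}, and its differential is computed in \cite{CK,Mat,BT}. These computations do not provide a product on the complex.

\subsection{The algebraic setup}\label{sec:setup}

Fix $0<k<n$, and let $\Par$ be the set of partitions $\la=(\la_1\ge\dots\ge\la_k\ge0)$ with $\la_1\le n-k$. Let $A$ be the free graded abelian group with basis $s_\la$, $\la\in\Par$, where $\deg s_\la=|\la|$. We set $s_\la=0$ for $\la\notin\Par$, and $h_j=s_{(j)}$. There is a unique associative product on $A$ with unit $h_0$ which satisfies the signed Pieri rule
\begin{equation}\label{eq:pieri}
s_\la\, h_j=\sum_\nu (-1)^{\eta(\la,\nu)}s_\nu,\qquad
\eta(\la,\nu)=\sum_{r<r'}(\nu_r-\la_r)\,\nu_{r'} .
\end{equation}
The sum is over all $\nu$ such that $\nu/\la$ is a horizontal strip with $j$ boxes. The ring $A$ is not graded commutative in general. It is the \emph{odd cohomology ring of the Grassmannian}, introduced algebraically by Ellis, Khovanov and Lauda \cite{EKL}, and the $s_\la$ are the odd Schur functions, see Proposition~\ref{prop:odd}. The structure constants of $A$ are the signed counts of Littlewood--Richardson tableaux found by Ellis \cite{Ellis}.

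We adjoin to $A$ an element $e$ of degree $0$:
\begin{equation}\label{eq:crossed}
\tA=A\oplus Ae,\qquad e^2=e,\qquad
ea=\begin{cases}ae&\text{if $a\in A$ has even degree,}\\ a(1-e)&\text{if $a\in A$ has odd degree.}\end{cases}
\end{equation}
The differential of $\tA$ is the graded commutator with $h_1$,
\begin{equation}\label{eq:d}
dx=h_1x-(-1)^{|x|}xh_1 .
\end{equation}
It preserves the subring $A$.

\subsection{The main results}

Two differential graded (dg) algebras are called quasi-isomorphic if they are connected by a chain of multiplicative quasi-isomorphisms.

\begin{theorem}\label{thm:main}
Let $0<k<n$ and let $R$ be a commutative ring. The singular cochain algebras of the oriented and the unoriented Grassmannian are quasi-isomorphic, as dg $R$-algebras, to
\[
\CC^*(\OGr_k(n);R)\simeq(\tA\otimes R,d),\qquad
\CC^*(\Gr_k(n);R)\simeq(A\otimes R,d).
\]
In particular, $\HH^*(\OGr_k(n);R)\cong\HH^*(\tA\otimes R,d)$ as graded rings. On cohomology, $\pi^*$ is induced by the inclusion $A\se\tA$, and the deck transformation is induced by $e\mapsto1-e$.
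\end{theorem}

To make the integral ring explicit, we split left multiplication by $h_1$ into two parts. Write $\la+\square_r$ for the diagram obtained by adding a box to row $r$ of $\la$. The \emph{content} of this box is $\la_r+1-r$. Define $D,D'\colon A\to A$ by
\begin{equation}\label{eq:D}
\begin{aligned}
Ds_\la&=\sum_{\square_r\text{ of odd content}}(-1)^{\la_1+\dots+\la_{r-1}+r-1}\,s_{\la+\square_r},\\
D's_\la&=\sum_{\square_r\text{ of even content}}(-1)^{\la_1+\dots+\la_{r-1}+r-1}\,s_{\la+\square_r},
\end{aligned}
\end{equation}
where only terms with $\la+\square_r\in\Par$ are kept. The kernels of $D$ and $D'$ have explicit bases, given in Lemma~\ref{lem:cubes}. We put $t=2e-1$, and we identify $A/2A$ with $\HH^*(\Gr_k(n);\F_2)$.

\begin{theorem}\label{thm:ring}
For all $0<k<n$ there is an isomorphism of graded rings
\[
\HH^*(\OGr_k(n);\Z)\cong
\frac{\bigl\{\tfrac12(u+vt)\ :\ u\in\ker D,\ v\in\ker D',\ u\equiv v \bmod 2A\bigr\}}
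{\bigl\langle Ds_\la\pm (D's_\la)t\ :\ \la\in\Par\bigr\rangle_\Z}.
\]
If the second factor has degree $q$, the product is given by
\begin{equation}\label{eq:product}
\frac{u+vt}{2}\cdot\frac{u'+v't}{2}
=\frac{\bigl(uu'+(-1)^qvv'\bigr)+\bigl(uv'+(-1)^qvu'\bigr)t}{4}.
\end{equation}
Every element $a$ of a homogeneous basis of $K\cap\ker\Sq^1$ has lifts $u_a\in\ker D$ and $v_a\in\ker D'$ of the same degree. As an abelian group, the ring is generated by $\ker D\oplus(\ker D')t$ and the classes $z_a=\frac12(u_a+v_at)$, subject only to the relations
\[
Ds_\la\pm(D's_\la)t=0,\qquad 2z_a=u_a+v_at .
\]
\end{theorem}

Thus the generators are found by linear algebra over $\F_2$ in the classical ring $\HH^*(\Gr_k(n);\F_2)$, and all their products are then given by \eqref{eq:pieri} and \eqref{eq:product}. No additive or multiplicative extension problem remains.

Taking $R=\F_2$ in Theorem~\ref{thm:main} has two further consequences. The extension \eqref{eq:gysin} splits for all $k$ and $n$, with an explicit formula for the anomalous products, see Corollary~\ref{cor:mod2}. Moreover $\Gr_k(n)$ is formal over $\F_2$, and so are all its Schubert varieties, see Corollary~\ref{cor:schubert}.

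\subsection{The method}

View $\R^n$ as a space of polynomials in one variable. Each point $a\in\R$ then defines a flag, and a plane $V$ lies in a Schubert cell of codimension $p$ for this flag exactly if its Wronskian vanishes to order $p$ at $a$. We consider cochains supported on the planes whose Wronskian has at least $p$ zeros in a given interval. Zeros in disjoint intervals add up, so these filtrations are compatible with cup products. The proof has four steps:
\begin{itemize}
\item[(I)] For every interval the filtration is equivalent to the skeleton filtration. As a result the cellular cochains form a dg algebra quasi-isomorphic to the singular cochains (Theorem~\ref{thm:strict}).
\item[(II)] Products with special classes are signed counts of real intersection points, and Descartes' rule of signs determines both the points and the signs (Proposition~\ref{prop:pieri}).
\item[(III)] These signs identify the ring with $\tA$ (Proposition~\ref{prop:odd}).
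\item[(IV)] The Leibniz rule forces the differential to be \eqref{eq:d} (Proposition~\ref{prop:differential}).
\end{itemize}
The product is noncommutative because two points on a line cannot be moved past each other.

Several of the ideas have predecessors. Eisenbud and Harris \cite{EH} used the Wronskian to show that Schubert varieties for these flags intersect properly. Eremenko and Gabrielov \cite{EG} computed the degree of the real Wronski map as a signed count of standard tableaux, and Soprunova and Sottile \cite{SS} extended this to skew shapes. Their counts correspond to multiplication by powers of $h_1$. A differential on odd symmetric polynomials was introduced by Ellis and Qi \cite{EQ} for the purposes of categorification, and Eberhardt, Naisse and Wilbert \cite{ENW} related odd algebras to the real points of Springer fibers. The homological tools in step (I) are Deligne's d\'ecalage \cite{Deligne} and Lurie's theorem on locally constant algebras on the line \cite{Lurie}. The latter is not needed for the statements about cohomology rings.

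\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes coordinates and orientations on Schubert cells. Step (I) is carried out in Section~\ref{sec:general}, step (II) in Section~\ref{sec:pieri}, and steps (III) and (IV) in Section~\ref{sec:presentation}. We pass to cohomology in Section~\ref{sec:rings}. Section~\ref{sec:discussion} treats other spaces to which the method applies, and says what it leaves open. Appendix~\ref{sec:appendix} contains the two homological statements that we use.

\section{Schubert cells, Wronskians and notation}\label{sec:notation}

In this section we recall the relation between Schubert cells and Wronskians, and we fix the conventions on which all later signs depend.

\subsection{Cells and their equations}

Let $E$ be the space of real polynomials in $z$ of degree less than $n$. We regard $\Gr_k(n)$ as the Grassmannian of $E$, and we write $X=\OGr_k(n)$. For $\la\in\Par$, we call the numbers $c_r=\la_r+k-r$ the \emph{pivots} of $\la$. They satisfy $n>c_1>\dots>c_k\ge0$.

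Let $C_\la$ be the set of planes $V$ such that the degrees of the nonzero elements of $V$ are $c_1,\dots,c_k$. These are the cells of the Schubert CW structure, and $\dim C_\la=|\la|$. For $a\in\R$, let $\Omega_\la(a)$ be the set of planes whose nonzero elements vanish at $a$ to the orders $c_1,\dots,c_k$. Both sets lie in the affine chart of all planes with a basis of the form
\begin{equation}\label{eq:chart}
g_r=(z-a)^{c_r}+\sum_{c\text{ not a pivot}}y_{rc}\,(z-a)^c,\qquad r=1,\dots,k.
\end{equation}
In this chart, $C_\la$ is given by $y_{rc}=0$ for $c>c_r$, and $\Omega_\la(a)$ is given by $y_{rc}=0$ for $c<c_r$.

There are $\la_r$ functions $y_{rc}$ with $c<c_r$. We list them by increasing $r$, and for fixed $r$ by decreasing $c$. This ordered list will be called \emph{the equations of} $\Omega_\la(a)$. For a tangent vector $\xi\in\Hom(V,E/V)$, the numbers $dy_{rc}(\xi)$ are the coordinates of $\xi(g_r)$ in the basis of $E/V$ formed by the non-pivot powers of $z-a$.

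The equations of $\Omega_\la(a)$ restrict to coordinates on $C_\la$. They depend continuously on $a$, so they define an orientation of $C_\la$ which does not depend on $a$. We always use this orientation.

We will need the following observation. Let $V\in\Omega_\la(a)\cap C_\nu$, and let $d_r$ be the pivots of $\nu$. The elements of $V$ of order at least $c_r$ at $a$ form a subspace of dimension $r$, and those of degree at most $d_r$ form a subspace of dimension $k-r+1$. These subspaces meet nontrivially, so $c_r\le d_r$. Hence
\begin{equation}\label{eq:contain}
\la\se\nu,\qquad\text{and if $\la=\nu$ then }V=\Span\bigl((z-a)^{c_1},\dots,(z-a)^{c_k}\bigr).
\end{equation}

\subsection{The Wronskian}

For $V\in X$, let $\Wr(V)$ be the Wronskian determinant of a positively oriented basis. It is defined up to a positive factor, and reversing the orientation changes its sign. For monomials we have
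\[
\Wr(z^{c_k},\dots,z^{c_1})=\prod_{r<r'}(c_r-c_{r'})\cdot z^{|\la|},
\]
with a positive constant. Applying this to highest and to lowest terms shows that $\Wr(V)\ne0$ and that
\begin{equation}\label{eq:wr}
\deg\Wr(V)=|\la|\ \text{ for }V\in C_\la,\qquad
\operatorname{ord}_a\Wr(V)=|\la|\ \text{ for }V\in\Omega_\la(a).
\end{equation}

The Wronskian also labels the sheets of $\pi$. For $\eps=\pm$, let $C_\la^\eps\se X$ be the lift of $C_\la$ on which the leading coefficient of $\Wr$ has sign $\eps$. Let $\Omega^\eps_\la(a)\se X$ be the lift of $\Omega_\la(a)$ on which the lowest Taylor coefficient of $\Wr$ at $a$ has sign $\eps$. On $\Omega_\la^+(a)$, the basis $(g_k,\dots,g_1)$ from \eqref{eq:chart} is positively oriented.

Fix a generator $\omega$ of $\HH^1(\R,\R\setminus0;\Z)$. A point and an ordered system of coordinates around it determine a generator $\omega\times\dots\times\omega$ of the compactly supported cohomology of a cell. In this way our orientations define a basis $\sigma^\eps_\la$ of the cellular cochains
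\[
\Cell^p(X)=\HH^p(X_p,X_{p-1};\Z)=\bigoplus_{|\la|=p,\ \eps=\pm}\HH^p_c(C^\eps_\la;\Z).
\]
The deck transformation exchanges $\sigma_\la^+$ and $\sigma_\la^-$.

\section{Generalities on cellular cup products}\label{sec:general}

Cellular cochains do not usually carry an associative product. In this section we construct one, using only two properties of the Wronskian. Coefficients are taken in a commutative ring $R$ and omitted from the notation.

Let $B$ be the group of affine maps $\varphi(z)=sz+a$ of the real line with $s>0$.

\begin{definition}\label{def:wronskian}
A \emph{Wronskian complex} is a finite CW complex $Y$ with a continuous right action of $B$ and a continuous map $W\colon Y\to\PP(\R[z]_{\le N})$, for some $N$, such that
\begin{itemize}
\item[(W1)] the $p$-skeleton is $Y_p=\{y:\deg W(y)\le p\}$ for all $p$;
\item[(W2)] $W(y\varphi)=W(y)\circ\varphi$ for all $y\in Y$ and $\varphi\in B$.
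\end{itemize}
A morphism is a continuous $B$-equivariant map that commutes with $W$.
\end{definition}

The group $B$ acts on $E$ by substitution. By \eqref{eq:wr} and the chain rule, $X$ and $\Gr_k(n)$ are Wronskian complexes. The covering map and the deck transformation are morphisms.

\begin{theorem}\label{thm:strict}
For every Wronskian complex $Y$, the cellular cochain complex $\Cell^*(Y)$ has the structure of a unital associative dg algebra, natural in $Y$ and $R$, which is quasi-isomorphic to the singular cochain algebra $\CC^*(Y)$. The resulting isomorphism of cohomology rings is natural as well.
\end{theorem}

\subsection{Counting zeros in an interval}

Let $J\se\R$ be a nonempty compact interval, possibly a point. Put
\[
Z_p(J)=\{y\in Y:\ W(y)\text{ has at least $p$ zeros in $J$, counted with multiplicity}\}.
\]
This set is closed. Indeed, it is empty for $p>N$, and for $0\le p\le N$ it is the preimage under $W$ of the image of the compact space $J^p\times\PP(\R[z]_{\le N-p})$. By (W1), it is disjoint from $Y_{p-1}$.

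\begin{lemma}\label{lem:flow}
The inclusion $Y_{p-1}\se Y\setminus Z_p(J)$ induces an isomorphism on cohomology.
\end{lemma}

\begin{proof}
Both spaces are empty for $p=0$, so let $p\ge1$. The group $B$ preserves the skeleta, so after a translation we may assume $0\in J$. Write $U=Y\setminus Z_p(J)$ and $W(y)=\sum_c w_cz^c$, and define
\[
\theta(y)=\sum_{c\ge p}|w_c|\Big/\sum_{c<p}|w_c|\ \in[0,\infty].
\]
This is a continuous function on the compact space $Y$ with zero set $Y_{p-1}$. Hence the open sets $U_\epsilon=\{\theta<\epsilon\}$ form a neighborhood basis of $Y_{p-1}$. In particular $U_\epsilon\se U$ for small $\epsilon$. Since $0\in J$, the function $\theta$ is finite on $U$.

Consider the maps $\varphi_s(z)=sz$ for $0<s\le1$. The zeros of $W(y\varphi_s)$ in $J$ correspond to the zeros of $W(y)$ in $sJ\se J$, so $\varphi_s$ maps $U$ into itself. We also have $\theta(y\varphi_s)\le s\,\theta(y)$. Thus $\varphi_s$ maps $U_\epsilon$ into itself, and it maps any given compact subset of $U$ into $U_\epsilon$ once $s$ is small. It follows that every map of pairs from a disk and its boundary to $(U,U_\epsilon)$ can be deformed, through maps of pairs, into $U_\epsilon$. So $U_\epsilon\se U$ is a weak equivalence for all small $\epsilon$.

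Finally, the subcomplex $Y_{p-1}$ has arbitrarily small neighborhoods which deformation retract onto it. Therefore $\HH^*(U)\cong\varinjlim_\epsilon\HH^*(U_\epsilon)\cong\HH^*(Y_{p-1})$.
\end{proof}

\subsection{Cochains with supports}

The \emph{support} of a singular cochain $\alpha$ is the complement of the union of all open sets on which $\alpha$ restricts to zero. We have
\[
\supp d\alpha\se\supp\alpha,\qquad \supp(\alpha\cup\beta)\se\supp\alpha\cap\supp\beta .
\]
The cochains with empty support form a dg ideal of $\CC^*(Y)$, which is acyclic by the theorem on small simplices. Let $S^*(Y)$ be the quotient. It is a dg algebra quasi-isomorphic to $\CC^*(Y)$.

For every subspace $U\se Y$ the restriction $S^*(Y)\to S^*(U)$ is surjective, so its kernel computes $\HH^*(Y,U)$. If $U$ is open, this kernel consists of the cochains supported in $Y\setminus U$. For compact intervals $J$ and nonempty open intervals $I$, we define finite decreasing filtrations of $S^*(Y)$ by
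\[
F^p(J)=\{\alpha:\supp\alpha\se Z_p(J)\},\qquad
F^p(I)=\bigcup_{J\se I}F^p(J).
\]
Both are contained in the skeleton filtration $\ker\bigl(S^*(Y)\to S^*(Y_{p-1})\bigr)$. By Lemma~\ref{lem:flow}, and because the union is directed, these inclusions are quasi-isomorphisms. So for every interval $I$, compact or open,
\begin{equation}\label{eq:pure}
\HH^i\bigl(F^p(I)/F^{p+1}(I)\bigr)=\HH^i(Y_p,Y_{p-1})=
\begin{cases}\Cell^p(Y)&i=p,\\0&i\ne p.\end{cases}
\end{equation}
Define a subcomplex $G^*(I)\se S^*(Y)$ by
\[
G^p(I)=\{\alpha\in F^p(I)\text{ of degree }p:\ d\alpha\in F^{p+1}(I)\}.
\]
By \eqref{eq:pure} and Lemma~\ref{lem:decalage}, we obtain quasi-isomorphisms
\begin{equation}\label{eq:zigzag}
S^*(Y)\longleftarrow G^*(I)\longrightarrow\Cell^*(Y).
\end{equation}
They are compatible with inclusions of intervals. The second one is surjective, and we write it as $\alpha\mapsto[\alpha]$.

\subsection{The product}

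We write $I_1<I_2$ if every point of $I_1$ is smaller than every point of $I_2$.

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
If $J_1<J_2$ are compact intervals in a compact interval $J$, then $Z_p(J_1)\cap Z_q(J_2)\se Z_{p+q}(J)$. So for open intervals $I_1<I_2$ contained in an open interval $I$ we have
\[
F^p(I_1)\cdot F^q(I_2)\se F^{p+q}(I),
\]
where the dot denotes the cup product. By the Leibniz rule, this implies $G^p(I_1)\cdot G^q(I_2)\se G^{p+q}(I)$. The cup product also induces a pairing of the filtration quotients, and hence of the groups \eqref{eq:pure}. This is a pairing $\Cell^p(Y)\otimes\Cell^q(Y)\to\Cell^{p+q}(Y)$, characterized by
\begin{equation}\label{eq:cellproduct}
[\alpha]\cdot[\beta]=[\alpha\cup\beta],\qquad \alpha\in G^*(I_1),\ \beta\in G^*(I_2).
\end{equation}

The pairing does not depend on $I$, and it does not change when $I_1$ and $I_2$ are shrunk. Every pair $I_1<I_2$ is contained in a pair $(-\infty,a)<(a,\infty)$. For $a<b$, the two pairs of this form both contain the pair $(-\infty,a)<(b,\infty)$. Hence the product \eqref{eq:cellproduct} is independent of the choice of $I_1<I_2$.

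Representing three cellular cochains on intervals $I_1<I_2<I_3$ shows that the product is associative. The cochain $1$ lies in every $G^0(I)$ and gives a unit. The Leibniz rule is inherited from $S^*(Y)$. Every cohomology class of $Y$ is represented by a cocycle in $G^*(I)$ for every $I$, so by \eqref{eq:cellproduct} the isomorphism on cohomology induced by \eqref{eq:zigzag} is multiplicative. All these constructions are natural in $Y$ and $R$.

It remains to compare the dg algebras. With the cup product taken from left to right, $I\mapsto G^*(I)$ is a prefactorization algebra on $\R$ in the sense of Appendix~\ref{sec:appendix}. By \eqref{eq:cellproduct}, the two maps in \eqref{eq:zigzag} are quasi-isomorphisms from it to the constant prefactorization algebras of $S^*(Y)$ and $\Cell^*(Y)$. Proposition~\ref{prop:lurie} shows that these two dg algebras are quasi-isomorphic.
\end{proof}

\section{The signed Pieri rule}\label{sec:pieri}

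We return to $X=\OGr_k(n)$, with integer coefficients. The goal of this section is to compute the following products in $\Cell^*(X)$.

\begin{proposition}\label{prop:pieri}
Let $\la\in\Par$ and $0\le j\le n-k$. If $\eps'=(-1)^j\eps$, then
\[
\sigma_\la^{\eps'}\cdot\sigma_{(j)}^{\eps}=\sum_\nu(-1)^{\eta(\la,\nu)}\sigma_\nu^{\eps},
\]
where the sum is over all $\nu\in\Par$ such that $\nu/\la$ is a horizontal strip with $j$ boxes. If $\eps'\ne(-1)^j\eps$, the product is zero.
\end{proposition}

\subsection{Products as intersection numbers}

\begin{lemma}\label{lem:intersection}
Let $|\nu|=|\la|+|\mu|$. Suppose that at each point of
\[
T=\Omega_\la^{\eps'}(0)\cap\Omega_\mu^{\eps}(1)\cap C_\nu^{\eps''}
\]
the equations of $\Omega_\la(0)$, followed by those of $\Omega_\mu(1)$, have nonzero Jacobian determinant on the oriented cell $C_\nu^{\eps''}$. Then $T$ is finite, and the coefficient of $\sigma_\nu^{\eps''}$ in $\sigma_\la^{\eps'}\cdot\sigma_\mu^\eps$ is the sum of the signs of these determinants.
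\end{lemma}

\begin{proof}
Put $p=|\la|$ and $q=|\mu|$, and abbreviate $Z_p(\{a\})$ to $Z_p(a)$. Choose $\alpha\in G^p(\{0\})$ with $[\alpha]=\sigma_\la^{\eps'}$. On the manifold $X\setminus Z_{p+1}(0)$, the cochain $\alpha$ is a cocycle supported on $Z_p(0)\setminus Z_{p+1}(0)$. By \eqref{eq:wr}, this is a closed submanifold of codimension $p$ whose components are the $\Omega_\kappa^\pm(0)$ with $|\kappa|=p$. So the class of $\alpha$ in cohomology with these supports is an integer combination of the Thom classes of the components, cooriented by their equations.

By \eqref{eq:contain}, each $p$-cell $C_\kappa^\pm$ meets $Z_p(0)$ in exactly one point. The Wronskian there is a multiple of $z^p$, so the point lies on $\Omega_\kappa^\pm(0)$, with the same sign. The equations of $\Omega_\kappa(0)$ are oriented coordinates on $C_\kappa$. The coefficient of this Thom class is therefore the coefficient of $\sigma_\kappa^\pm$ in $[\alpha]$. Thus $\alpha$ represents the Thom class of $\Omega_\la^{\eps'}(0)$. In the same way, a cochain $\beta\in G^q(\{1\})$ with $[\beta]=\sigma_\mu^\eps$ represents the Thom class of $\Omega_\mu^\eps(1)$ on $X\setminus Z_{q+1}(1)$.

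The product is $[\alpha\cup\beta]$. The restriction of $\alpha\cup\beta$ to $X_{p+q}$ is supported on the compact set where $\Wr$ is a constant multiple of $z^p(z-1)^q$. This set lies in the union of the open $(p+q)$-cells, and it misses $Z_{p+1}(0)$ and $Z_{q+1}(1)$. It contains $T$ as a closed subset, so $T$ is compact and discrete. By excision, the component of $[\alpha\cup\beta]$ in $\HH_c^{p+q}(C_\nu^{\eps''};\Z)$ is the product of the restrictions of the two Thom classes. This product is supported on $T$. Near a point of $T$ it is the pullback of $\omega\times\dots\times\omega$ under the combined list of equations, which proves the claim.
\end{proof}

\subsection{The intersection points}

Fix $\la,\nu\in\Par$ with $|\nu|=|\la|+j$. By \eqref{eq:contain} we may assume $\la\se\nu$. Let $c_r$ and $d_r$ be the pivots of $\la$ and $\nu$, and put
\[
m_r=\nu_r-\la_r=d_r-c_r,\qquad
E_r=\Span(z^{c_r},\dots,z^{d_r}),\qquad
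E'=E_1+\dots+E_k .
\]
We have $\dim E'\le\sum_r(m_r+1)=k+j$. Equality holds exactly if $d_{r+1}<c_r$ for all $r<k$, that is, if $\nu/\la$ is a horizontal strip. The next lemma follows the classical proof of Pieri's formula \cite[\S9.4]{Fulton}, with Descartes' rule in place of general position.

\begin{lemma}\label{lem:point}
The set $\Omega_\la(0)\cap\Omega_{(j)}(1)\cap C_\nu$ is empty unless $\nu/\la$ is a horizontal strip. In that case it consists of one plane $V$, which has the following properties.
\begin{enumerate}
\item $V$ has a basis of monic polynomials $f_r\in E_r$ of degree $d_r$. The coefficient $\alpha_r$ of $z^{c_r}$ in $f_r$ has sign $(-1)^{m_r}$.
\item $V$ contains a polynomial $g=\sum_r\beta_rf_r$ whose lowest Taylor term at $1$ is $(z-1)^{k+j-1}$. The sign of $\beta_r$ is $(-1)^{r-1+m_1+\dots+m_{r-1}}$.
\item $\Wr(f_k,\dots,f_1)$ is a positive multiple of $z^{|\la|}(z-1)^j$.
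\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be in the intersection. Suppose that $d_{r+1}<c_r$, where we allow $0\le r\le k$ by setting $c_0=n$ and $d_{k+1}=-1$. Comparing dimensions gives
\begin{equation}\label{eq:split}
V=\{f\in V:\operatorname{ord}_0f\ge c_r\}\oplus\{f\in V:\deg f\le d_{r+1}\}.
\end{equation}
If $0\le c<n$ and $z^c\notin E'$, then $d_{r+1}<c<c_r$ for some $r$, and \eqref{eq:split} shows that $z^c$ occurs in no element of $V$. Hence $V\se E'$.

Since $V\in\Omega_{(j)}(1)$, it contains a nonzero $g$ vanishing to order $k+j-1$ at $1$. By Descartes' rule, the coefficients of any nonzero polynomial vanishing to at least this order have at least $k+j-1$ sign changes. This forces $\dim E'=k+j$, so $\nu/\la$ is a horizontal strip.

Now assume that $\nu/\la$ is a horizontal strip. By counting dimensions, $E'$ contains a nonzero $g$ vanishing to order at least $k+j-1$ at $1$. By Descartes' rule, all its $k+j$ coefficients are nonzero and alternate in sign, its order at $1$ is exactly $k+j-1$, and it has no other positive zero. In particular $g$ is unique up to a scalar. We normalize it as in (2). It is then positive on $(1,\infty)$, so its leading coefficient is positive. Write $g=\sum\beta_rf_r$ with $f_r\in E_r$ monic. The signs in (1) and (2) follow from the alternation.

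By \eqref{eq:split}, a plane $V$ in the intersection is the direct sum of the spaces $V\cap E_r$. As it contains $g$, it must be $\Span(f_1,\dots,f_k)$. Conversely, this plane lies in $\Omega_\la(0)\cap C_\nu$, so its Wronskian has degree $|\la|+j$ and order $|\la|$ at $0$. It lies in $\Omega_\mu(1)$ for some $\mu$, and $\mu_1\ge j$ because it contains $g$. By \eqref{eq:wr} we have $|\mu|\le j$, so $\mu=(j)$. This also proves (3), since the leading coefficient of $\Wr(f_k,\dots,f_1)$ is positive.
\end{proof}

\subsection{The signs}

\begin{proof}[Proof of Proposition~\ref{prop:pieri}]
Let $\nu/\la$ be a horizontal strip, and let $V$ be the plane of Lemma~\ref{lem:point}. By part (3) of the lemma, the lift of $V$ to $\Omega_{(j)}^\eps(1)$ lies in $C_\nu^\eps$ and in $\Omega_\la^{\eps'}(0)$ with $\eps'=(-1)^j\eps$. By Lemma~\ref{lem:intersection}, it remains to show that the Jacobian determinant at $V$ is nonzero and has sign $(-1)^{\eta(\la,\nu)}$.

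The oriented coordinates on $C_\nu$ are the coefficients $x_{rc}$ of $z^c$ in the $r$-th vector of the reduced echelon basis, where $c<d_r$ and $c\notin\{d_1,\dots,d_k\}$. At $V$ this basis is $f_1,\dots,f_k$, and a tangent vector $\xi$ to $C_\nu$ satisfies $\xi(f_r)=\sum_c dx_{rc}(\xi)\,z^c$. Call $x_{rc}$ \emph{old} if $c<c_r$, and \emph{new} if $c_r\le c<d_r$. In our ordering, row $r$ consists of $m_r$ new coordinates followed by $\la_r$ old ones.

(1) We move all new coordinates behind all old ones, keeping the order within each group. The sign of this permutation is $-1$ raised to the power
\begin{equation}\label{eq:sign1}
\sum_r m_r(\la_r+\la_{r+1}+\dots+\la_k).
\end{equation}

(2) We compare the equations $y_{rc}$, $c<c_r$, of $\Omega_\la(0)$ with the old coordinates. The basis \eqref{eq:chart} of $V$ is $f_r/\alpha_r$, and
\[
E/V=\bigoplus_{i=1}^k E_i/\R f_i\ \oplus\ \Span(z^c:z^c\notin E').
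\]
The new coordinates of row $r$ move $f_r$ only within $E_r/\R f_r$. Hence the $dy_{rc}$ involve only the old coordinates of row $r$. Up to the factor $\alpha_r^{-1}$, they are obtained from these by changing the basis $(z^{c_i},\dots,z^{d_i-1})$ of $E_i/\R f_i$ to $(z^{c_i+1},\dots,z^{d_i})$, for each $i>r$. If $m_i>0$, then $z^{d_i}\equiv-\alpha_iz^{c_i}$ modulo $f_i$ and the intermediate powers of $z$. So this change of basis has determinant $(-1)^{m_i}\alpha_i$, which is positive. The block of row $r$ therefore has sign $\sgn(\alpha_r)^{\la_r}$. Altogether we obtain the exponent
\begin{equation}\label{eq:sign2}
\sum_r m_r\la_r .
\end{equation}

(3) By step (2) the Jacobian matrix is block triangular, and it remains to compare the $j$ equations of $\Omega_{(j)}(1)$ with the $j$ new coordinates. Both lists are ordered by decreasing exponent, and we may reverse both. If the old components of $\xi$ vanish, then
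\begin{equation}\label{eq:xig}
\xi(g)=\sum_r\beta_r\sum_{c_r\le c<d_r}dx_{rc}(\xi)\,z^c\ \in E'/V.
\end{equation}
Orient $E'$ by its monomials in increasing order, and orient $V$ by $(f_k,\dots,f_1)$. Orient $E'/V$ so that $V$ followed by $E'/V$ gives the orientation of $E'$. We compute the signs of two bases of $E'/V$.

The first basis consists of the monomials occurring in \eqref{eq:xig}, in increasing order. A positive basis of $E'$ is formed by the blocks $(z^{c_r},\dots,z^{d_r-1},f_r)$ for $r=k,\dots,1$. When we move the $f_i$ to the front, each monomial of block $r$ is passed by $f_r,\dots,f_1$. So the first basis has sign $(-1)^{\sum_r rm_r}$.

For the second basis, identify $E'$ with $\R[z]/(z-1)^{k+j}$ by Taylor expansion at $1$. The matrix of this map has entries $\binom{c}{i}$, where $z^c\in E'$ and $0\le i<k+j$. Its determinant is a Vandermonde determinant divided by a product of factorials, so it is positive. Thus the increasing powers of $z-1$ form a positive basis. Let $g_1=g,g_2,\dots,g_k$ be the basis \eqref{eq:chart} of $V\in\Omega_{(j)}(1)$. By Lemma~\ref{lem:point}(3), the basis $(g_k,\dots,g_1)$ of $V$ is positive. The basis
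\[
\bigl(g_k,\dots,g_2,\ (z-1)^{k-1},\dots,(z-1)^{k+j-2},\ g_1\bigr)
\]
of $\R[z]/(z-1)^{k+j}$ is unitriangular with respect to the powers of $z-1$, hence positive. So the classes of $(z-1)^{k-1},\dots,(z-1)^{k+j-2}$ form a basis of $E'/V$ of sign $(-1)^j$.

The differentials of the equations of $\Omega_{(j)}(1)$ are the coordinates of \eqref{eq:xig} in the second basis. The last block is therefore invertible, with sign $(-1)^{j+\sum_r rm_r}\prod_r\sgn(\beta_r)^{m_r}$. By Lemma~\ref{lem:point}(2) and $j=\sum_r m_r$, the corresponding exponent is congruent mod~2 to
\begin{equation}\label{eq:sign3}
\sum_{r<r'}m_rm_{r'} .
\end{equation}

The sum of \eqref{eq:sign1}, \eqref{eq:sign2} and \eqref{eq:sign3} is congruent to $\sum_{r<r'}m_r(\la_{r'}+m_{r'})=\eta(\la,\nu)$.
\end{proof}

\section{Presentation of the cochain algebra}\label{sec:presentation}

In this section we identify $\Cell^*(X)$ with $\tA$, first as a ring and then as a complex.

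\subsection{Odd symmetric functions}

We recall the definitions from \cite{EK,EKL} in the form given in \cite[\S2]{Ellis}. The ring $\OL$ of odd symmetric functions is generated by $h_1,h_2,\dots$, with $h_0=1$, subject to
\begin{equation}\label{eq:oddrelations}
\begin{aligned}
h_ah_b&=h_bh_a&&\text{if $a+b$ is even,}\\
h_ah_b+(-1)^ah_bh_a&=(-1)^ah_{a+1}h_{b-1}+h_{b-1}h_{a+1}&&\text{if $a+b$ is odd and $b\ge1$.}
\end{aligned}
\end{equation}
Put $N(\la)=\sum_{r<r'}\la_r\la_{r'}$. For a semistandard tableau $T$, let $N^<(T)$ be the number of pairs of boxes in which the first box lies in a strictly higher row and has a strictly smaller entry than the second. The odd Schur functions $s_\la$ form the basis of $\OL$ defined by the unitriangular system
\begin{equation}\label{eq:kostka}
h_{\mu_1}h_{\mu_2}\cdots=\sum_\la\ \sum_{T}(-1)^{N(\la)+N^<(T)}s_\la .
\end{equation}
Here $\mu$ is any partition, and $T$ runs over the semistandard tableaux of shape $\la$ and weight $\mu$. The odd cohomology ring of the Grassmannian is the quotient of $\OL$ by the span of the $s_\la$ with $\la\notin\Par$, see \cite[\S5]{EKL} and \cite[\S7]{BK}.

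We use one further fact, from \cite[\S2.1]{Ellis}. There is an anti-automorphism $\psi$ of $\OL$ which fixes every $h_j$, and it satisfies
\begin{equation}\label{eq:psi}
\psi(s_\la)=(-1)^{N(\la)+\sum_r(r-1)\la_r}s_\la .
\end{equation}

\subsection{The ring structure}

Put $\sigma_\la=\sigma_\la^++\sigma_\la^-$, and $\sigma_\la=0$ for $\la\notin\Par$. The nonzero $\sigma_\la$ are the pullbacks of the basis of $\Cell^*(\Gr_k(n))$. By the naturality in Theorem~\ref{thm:strict}, they span a dg subalgebra of $\Cell^*(X)$, which we identify with $\Cell^*(\Gr_k(n))$.

\begin{proposition}\label{prop:odd}
The ring $A$ of Section~\ref{sec:setup} exists, is unique, and is the odd cohomology ring of the Grassmannian with its basis of odd Schur functions. The assignment $s_\la\mapsto\sigma_\la$, $e\mapsto\sigma_\emptyset^+$ defines isomorphisms of graded rings
\[
A\cong\Cell^*(\Gr_k(n)),\qquad \tA\cong\Cell^*(X).
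\]
\end{proposition}

\begin{proof}
Summing Proposition~\ref{prop:pieri} over $\eps$ and $\eps'$ shows that the $\sigma_\la$ satisfy \eqref{eq:pieri}. This gives existence. By \eqref{eq:pieri}, the product $h_{\la_1}\cdots h_{\la_k}$ equals $s_\la$ plus terms which are larger in the dominance order. So the $h_j$ generate, and \eqref{eq:pieri} determines the product. This gives uniqueness and the first isomorphism.

Next we check the relations \eqref{eq:oddrelations} in $A$. For all $a,b\ge0$, the rule \eqref{eq:pieri} gives
\[
h_ah_b=\sum_{c=0}^{\min(a,b)}(-1)^{(b+1)c}s_{(a+b-c,c)} .
\]
This is symmetric in $a$ and $b$ when $a+b$ is even. Let $a+b$ be odd. Then both sides of the second relation are sums of the terms $(-1)^{ac}\bigl(1+(-1)^{a+c}\bigr)s_{(a+b-c,c)}$. The range is $c\le\min(a,b)$ on the left and $c\le\min(a+1,b-1)$ on the right. Only $c\equiv a\bmod2$ contributes, and for such $c$ the two conditions are equivalent. We obtain a surjective homomorphism $\OL\to A$.

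With $m_r=\nu_r-\la_r$, expanding $N(\nu)$ gives
\[
\eta(\la,\nu)=N(\nu)-N(\la)-\sum_r m_r(\la_1+\dots+\la_{r-1}).
\]
A semistandard tableau $T$ is a chain of horizontal strips. When we add this identity along the chain, the terms $N$ telescope and the last sums add up to $N^<(T)$. Thus \eqref{eq:kostka} holds in $A$. By unitriangularity, $\OL\to A$ sends each odd Schur function $s_\la$ to the element of the same name, which is zero for $\la\notin\Par$. So $A$ is the odd cohomology ring.

Finally, put $e=\sigma_\emptyset^+$, so that $1-e=\sigma_\emptyset^-$. The case $j=0$ of Proposition~\ref{prop:pieri} gives
\begin{equation}\label{eq:sheets}
e^2=e,\qquad \sigma_\la e=\sigma_\la^+,\qquad \sigma_\la(1-e)=\sigma_\la^- .
\end{equation}
Hence $\Cell^*(X)=A\oplus Ae$. The case $\la=\emptyset$ gives $eh_j=h_je$ for even $j$, and $eh_j=h_j(1-e)$ for odd $j$. As the $h_j$ generate $A$, the relations \eqref{eq:crossed} follow.
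\end{proof}

In terms of $t=2e-1$, these relations read
\begin{equation}\label{eq:t}
t^2=1,\qquad tx=(-1)^{|x|}xt\quad\text{for homogeneous }x\in\tA .
\end{equation}

\subsection{The differential}

So far the choice of the generator $\omega$ has not mattered. Replacing $\omega$ by $-\omega$ multiplies $\sigma^\eps_\la$ by $(-1)^{|\la|}$.

\begin{proposition}\label{prop:differential}
For one of the two choices of $\omega$, the cellular differential of $\Cell^*(X)=\tA$ is given by \eqref{eq:d}.
\end{proposition}

\begin{proof}
Denote the cellular differential by $d_{\rm cell}$. The $1$-skeleton of $X$ consists of the oriented planes spanned by $1,\dots,z^{k-2}$ and a line in $\Span(z^{k-1},z^k)$. It is a circle with two vertices and two edges. So both $\sigma_{(1)}^+$ and $\sigma_{(1)}^-$ have coefficient $\pm1$ in $d_{\rm cell}\,e$. The deck transformation sends $d_{\rm cell}\,e$ to $d_{\rm cell}(1-e)=-d_{\rm cell}\,e$, so the two coefficients are opposite. We choose $\omega$ such that
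\[
d_{\rm cell}\,e=\sigma_{(1)}^+-\sigma_{(1)}^-=h_1e-h_1(1-e)=h_1e-eh_1 .
\]

Let $\Delta$ be the difference between $d_{\rm cell}$ and the operator \eqref{eq:d}. It is a graded derivation of degree $1$ with $\Delta t=0$. Applying it to $tx=(-1)^{|x|}xt$ gives $t\,\Delta x=(-1)^{|x|}(\Delta x)t$. On the other hand, $\Delta x$ has degree $|x|+1$, so \eqref{eq:t} gives $t\,\Delta x=-(-1)^{|x|}(\Delta x)t$. Since $t$ is invertible and $\tA$ is torsion-free, $\Delta x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:odd} and~\ref{prop:differential}, the dg algebras of integral cellular cochains of $X$ and $\Gr_k(n)$ are $(\tA,d)$ and $(A,d)$. By naturality in the coefficients, those with coefficients in $R$ are obtained by tensoring with $R$. Now apply Theorem~\ref{thm:strict}. The statements about $\pi^*$ and the deck transformation follow from naturality in $Y$ and \eqref{eq:sheets}.
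\end{proof}

\section{The cohomology rings}\label{sec:rings}

In this section we write out the differential in the Schubert basis and read off the cohomology rings over $\Z$ and $\F_2$.

\subsection{The operators $D$ and $D'$}

\begin{lemma}\label{lem:D}
For $a\in A$ we have $h_1a=Da+D'a$, $\ da=2Da$ and $d(at)=2(D'a)t$. In particular $D^2=(D')^2=0$.
\end{lemma}

\begin{proof}
Let $\nu=\la+\square_r$, and let $c=\la_r+1-r$ be the content of the new box. By \eqref{eq:pieri}, the coefficient of $s_\nu$ in $(-1)^{|\la|}s_\la h_1$ is $(-1)^{\la_1+\dots+\la_r}$. Passing from $\la$ to $\nu$ increases the exponent in \eqref{eq:psi} by $|\la|-\la_r+r-1=|\la|-c$. Applying $\psi$, we find that the coefficient of $s_\nu$ in $h_1s_\la$ is
\[
(-1)^{\la_1+\dots+\la_r+c}=(-1)^{\la_1+\dots+\la_{r-1}+r-1}.
\]
This shows that $h_1a=D'a+Da$ and $(-1)^{|a|}ah_1=D'a-Da$. The claims now follow from \eqref{eq:d} and $th_1=-h_1t$.
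\end{proof}

By Theorem~\ref{thm:main}, we have $A/2A=\HH^*(\Gr_k(n);\F_2)$ as rings. Here $h_1$ reduces to $w_1$, the only nonzero class of degree one. Since $(A,2D)$ is the cellular cochain complex, $D$ reduces to the Bockstein $\Sq^1$, and so $D'$ reduces to $\Sq^1+w_1$.

The next lemma is the familiar reason why all torsion in the cohomology of $\Gr_k(n)$ has order two, compare \cite{Ehresmann,BT}. Call a box of the $k\times(n-k)$ rectangle \emph{free} for $\la$ if it has odd content and can be added to or removed from $\la$. Whether a box of odd content is free depends only on which of its horizontal and vertical neighbors lie in $\la$, and these have even content. So adding or removing a free box does not change the set of free boxes. Such moves therefore divide $\Par$ into Boolean lattices, which we call \emph{cubes}. In each cube of positive dimension we mark one free box.

\begin{lemma}\label{lem:cubes}
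A basis of $\ker D$ is given by the $s_\la$ where $\la$ has no free box, together with the $Ds_\la$ where $\la$ lies in a cube of positive dimension and does not contain the marked box. Its reduction mod~2 is a basis of the kernel of $D$ on $A/2A$. The same holds for $D'$, with even content in place of odd content.
\end{lemma}

\begin{proof}
The complex $(A,D)$ is the direct sum of the subcomplexes spanned by the cubes. On a cube of dimension zero, $D=0$. Otherwise, write the summand as $M_0\oplus M_1$, where $M_1$ is spanned by the diagrams containing the marked box and $M_0$ by the others. The component $M_0\to M_1$ of $D$ adds this box with a sign, so it is an isomorphism. Hence the summand equals $M_0\oplus DM_0$, and $D$ maps $M_0$ isomorphically onto $DM_0$ and kills $DM_0$. This proves both statements.
\end{proof}

\subsection{Integer coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
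Since $ae+b(1-e)=\frac12\bigl((a+b)+(a-b)t\bigr)$, the ring $\tA$ consists of the elements $\frac12(u+vt)$ with $u,v\in A$ and $u\equiv v\bmod 2A$. By Lemma~\ref{lem:D},
\[
d\Bigl(\frac{u+vt}{2}\Bigr)=Du+(D'v)t .
\]
So the numerator in the theorem is the group of cocycles. The denominator is the group of coboundaries, because $\tA$ has the basis $\frac12(s_\la\pm s_\la t)$. The formula \eqref{eq:product} follows from \eqref{eq:t}, and Theorem~\ref{thm:main} gives the isomorphism of rings.

Now send a cocycle $\frac12(u+vt)$ to the class of $u$ in $A/2A$. The kernel of this map is $\ker D\oplus(\ker D')t$. By Lemma~\ref{lem:cubes}, its image is
\[
\ker\Sq^1\cap\ker(\Sq^1+w_1)=K\cap\ker\Sq^1 .
\]
Hence the lifts $u_a$ and $v_a$ exist, and the group of cocycles is obtained from $\ker D\oplus(\ker D')t$ by adjoining the $z_a$ subject to $2z_a=u_a+v_at$. Dividing by the coboundaries gives the stated presentation.
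\end{proof}

\begin{example}
We illustrate the signs for $k=2$ and $n=4$. The rule \eqref{eq:pieri} gives
\[
h_1^2=s_{2}+s_{11},\qquad s_2^2=s_{22},\qquad s_{11}^2=-s_{22},\qquad s_2s_{11}=s_{11}s_2=0 .
\]
Put $p=s_2+s_{11}$ and $m=s_2-s_{11}$. Then $p^2=m^2=0$ and $pm=mp=2s_{22}$. In degree $2$, the kernel of $D$ is spanned by the coboundary $p$, and $D'$ vanishes. So $\HH^2$ has a basis consisting of the two classes
\[
x=\tfrac12(p+pt),\qquad y=\tfrac12(p+mt),
\]
both of which have anomalous reductions mod~2. In degree $4$, the coboundaries are spanned by $s_{22}t$, and $s_{22}e$ generates $\HH^4\cong\Z$. From \eqref{eq:product} we get $x^2=0$, $\ y^2=s_{22}t$ and $xy=s_{22}e$. This recovers the ring $\Z[x,y]/(x^2,y^2)$ of $\OGr_2(4)\cong S^2\times S^2$.
\end{example}

\subsection{Mod 2 coefficients}

The next corollary answers question~c) of \cite[\S1.2]{MW1} for all $k$ and $n$. In particular, the extension class vanishes also in the cases where \cite{MW1} finds $\Ext^1_C(K,C)\ne0$, such as $\OGr_4(18)$ and $\OGr_6(12)$.

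\begin{corollary}\label{cor:mod2}
We have $\HH^*(\OGr_k(n);\F_2)=C\oplus Ke$, with $\delta(c+ae)=a$. If the second factor has degree $q$, the product is
\[
(c+ae)(c'+a'e)=cc'+\bigl(ca'+ac'+(q+1)aa'\bigr)e .
\]
In particular, \eqref{eq:gysin} splits as a sequence of $C$-modules.
\end{corollary}

\begin{proof}
In $\tA/2\tA$ we have $t=1$. By Lemma~\ref{lem:D}, $d(c+ae)=w_1a$ for $c,a\in A/2A$, which gives the additive statement. The map $\delta$ is the transfer of the double cover. On cellular cochains it sends $\sigma_\la^\pm$ to $s_\la$, so it sends $c+ae$ to $2c+a=a$.

For $b\in A/2A$ of degree $q$, the relations \eqref{eq:crossed} give $eb=be+qb$. Multiplying out yields the stated formula with an additional term $q\,ac'\in C$. But the cohomology ring is commutative, so the cocycles $ae\cdot c'=ac'e+q\,ac'$ and $c'\cdot ae=ac'e$ have the same class. Hence the additional term vanishes.
\end{proof}

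\section{Discussion of other spaces}\label{sec:discussion}

In this final section we apply Theorem~\ref{thm:strict} to some further spaces, and we indicate the limits of the method. Recall that a space is \emph{formal over} $\F_2$ if its mod~2 cochain algebra is quasi-isomorphic to its cohomology ring with zero differential.

\subsection{Schubert varieties}

Let $\mathcal Q\se\Par$ be a nonempty set of diagrams closed under taking subdiagrams. The union $Y_{\mathcal Q}$ of the cells $C_\la$, $\la\in\mathcal Q$, is a union of real Schubert varieties, and every Schubert variety is of this form. Let $A_{\mathcal Q}$ be the quotient of $A$ by the span of the $s_\la$ with $\la\notin\mathcal Q$.

\begin{corollary}\label{cor:schubert}
For every commutative ring $R$ there are quasi-isomorphisms of dg algebras
\[
\CC^*(Y_{\mathcal Q};R)\simeq(A_{\mathcal Q}\otimes R,d),\qquad
\CC^*(\pi^{-1}Y_{\mathcal Q};R)\simeq\bigl((A_{\mathcal Q}\oplus A_{\mathcal Q}e)\otimes R,d\bigr).
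\]
The space $Y_{\mathcal Q}$ is formal over $\F_2$. In particular this holds for $\Gr_k(n)$.
\end{corollary}

\begin{proof}
The group $B$ preserves every cell, so $Y_{\mathcal Q}$ and its preimage are Wronskian complexes, and their inclusions into $\Gr_k(n)$ and $X$ are morphisms. The restriction maps on cellular cochains are therefore homomorphisms of dg algebras. They are surjective, with kernels spanned by the cells with $\la\notin\mathcal Q$. Theorem~\ref{thm:strict} gives the first statement. The differential $2D$ of $A_{\mathcal Q}$ vanishes mod~2, which gives the second.
\end{proof}

Taking $Y_{\mathcal Q}=\Gr_k(n-1)$, we see that restriction from $\OGr_k(n)$ to $\OGr_k(n-1)$ is induced by discarding the diagrams that no longer fit in the rectangle.

\subsection{Remaining questions}

Theorem~\ref{thm:ring} takes a basis of $K\cap\ker\Sq^1$ as input. We have not given a closed formula for this basis, nor a minimal set of ring generators. Also, $\tA$ models the cochains only as an associative algebra. It determines Massey products and all Bockstein operations, but we make no claim about $\Sq^i$ for $i>1$.

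For the oriented partial flag manifolds studied in \cite{MW2}, the product of the Wronskians of the subspaces satisfies (W2). It does not satisfy (W1) in general. For example, on complete flags in $\R^3$ its degree on the open cell is $4$, while the dimension is $3$. Our construction therefore does not apply to these spaces.

\appendix
\section{Basics on filtered complexes and algebras on the line}\label{sec:appendix}

We collect the two homological statements used in Section~\ref{sec:general}. The first is a special case of Deligne's d\'ecalage \cite[\S1.3]{Deligne}, and we include its short proof.

\begin{lemma}\label{lem:decalage}
Let $S$ be a cochain complex with a decreasing filtration by subcomplexes, such that $F^p=S$ for $p\le0$ and $F^p=0$ for large $p$. Assume $\HH^i(F^p/F^{p+1})=0$ for $i\ne p$. Put
\[
G^p=\{\alpha\in F^pS^p:d\alpha\in F^{p+1}\},\qquad P^p=\HH^p(F^p/F^{p+1}),
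\]
and make $P$ a complex by the connecting homomorphisms. Then the inclusion $G\to S$ and the natural surjection $G\to P$ are quasi-isomorphisms.
\end{lemma}

\begin{proof}
For $m\in\Z$, define a subcomplex by $G_m^i=\{\alpha\in F^{i+m}S^i:d\alpha\in F^{i+m+1}\}$. These subcomplexes decrease with $m$, vanish for large $m$, and have union $S$. Moreover $G_0=G$. Let $P_m$ be the complex with $P_m^i=\HH^i(F^{i+m}/F^{i+m+1})$. The natural chain map $G_m\to P_m$ is surjective, and its kernel $L$ is given by
\[
L^i=F^{i+m+1}S^i+d\bigl(F^{i+m}S^{i-1}\bigr)\supseteq G_{m+1}^i .
\]
The complex $L/G_{m+1}$ is acyclic. Indeed, let $\gamma+d\beta$ represent a cocycle, with $\gamma\in F^{i+m+1}S^i$ and $\beta\in F^{i+m}S^{i-1}$. Then $d\gamma\in F^{i+m+2}$, so $\gamma\in G_{m+1}^i$, while $\beta\in L^{i-1}$.

Thus $G_m/G_{m+1}\to P_m$ is a quasi-isomorphism. By hypothesis $P_m=0$ for $m\ne0$. So $G_1$ is acyclic, and $G\to P$ is a quasi-isomorphism. Likewise $G\to G_m$ is a quasi-isomorphism for all $m<0$, and hence so is $G\to S$.
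\end{proof}

A \emph{prefactorization algebra} on $\R$ assigns a complex $\mathcal F(I)$ of $R$-modules to each nonempty open interval $I$. It comes with chain maps
\[
\mathcal F(I_1)\otimes\dots\otimes\mathcal F(I_m)\longrightarrow\mathcal F(I)
\]
for all $m\ge0$ and all open intervals $I_1<\dots<I_m$ in $I$. These maps are required to be compatible with composition, and to be the identity for $I_1=I$. A dg algebra $S$ defines a \emph{constant} prefactorization algebra, with $\mathcal F(I)=S$ and the maps given by multiplication. A morphism is a quasi-isomorphism if it is one for every $I$.

\begin{proposition}[Lurie]\label{prop:lurie}
If the constant prefactorization algebras of two dg $R$-algebras are connected by a chain of quasi-isomorphisms, then the two dg algebras are quasi-isomorphic.
\end{proposition}

\begin{proof}
Let $\mathcal D(R)$ be the derived $\infty$-category of $R$. The functor from complexes to $\mathcal D(R)$ is lax symmetric monoidal. So a prefactorization algebra defines an algebra in $\mathcal D(R)$ over the colored operad ${\rm Disk}(\R)$ of disjoint open intervals, and quasi-isomorphisms become equivalences. The constant prefactorization algebra of $S$ is the restriction of the associative algebra $S$ along the map ${\rm Disk}(\R)\to\mathbb E_{\R}\simeq\mathbb E_1$, which records the order of the intervals. By \cite[Theorem~5.4.5.9]{Lurie}, restriction along this map is fully faithful. Hence the two dg algebras are equivalent as $\mathbb E_1$-algebras in $\mathcal D(R)$. By \cite[Proposition~7.1.4.6]{Lurie}, the $\infty$-category of these algebras is the localization of the category of dg $R$-algebras at the quasi-isomorphisms. This proves the claim.
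\end{proof}

\end{document}
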